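\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Kurzweil's theorem for squares]{Quadratic sequences modulo one, Kurzweil's theorem and Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a quadratic polynomial with irrational leading coefficient $\alpha$, and let $\psi$ be a non-increasing function. We study the set of real numbers $x$ such that $\|P(n)-x\|<\psi(n)$ for infinitely many $n$.

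With no Diophantine assumption on $\alpha$, we prove that
\[\liminf_{n\to\infty}\ n\log n\,\|P(n)-x\|=0\]
for almost every $x$, and that the factor $n\log n$ is the best one valid for all $\alpha$. For $\psi(n)=n^{-\delta}$, $\delta\ge1$, the set has Hausdorff dimension $1/\delta$.

We also determine exactly the numbers $\alpha$ for which the sequence $(n^2\alpha)$ gives a set of full measure whenever $\sum\psi(n)$ diverges. This is the analogue for squares of Kurzweil's theorem. The property holds when the irrationality exponent of $\alpha$ is less than $3$ and fails when it exceeds $3$. At the critical exponent it depends on the prime factors of the denominators of the approximations to $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

Kurzweil's answer \cite{Ku} to a question of Steinhaus is the model for the following problem. Let $(x_n)_{n\ge1}$ be a sequence in the circle $\T=\R/\Z$, and let $\psi$ be a positive non-increasing function. Write $\|\cdot\|$ for the distance to the nearest integer, and consider
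\[
W\big((x_n),\psi\big)=\big\{x\in\T:\ \|x_n-x\|<\psi(n)\text{ for infinitely many }n\big\}.
\]
This set is Lebesgue null if $\sum\psi(n)<\infty$, and its Hausdorff dimension is at most $1/\delta$ if $\psi(n)=n^{-\delta}$ with $\delta\ge1$. For which sequences are these two bounds sharp? As in \cite{BC}, we call $(x_n)$ a \emph{Borel--Cantelli sequence} if $W((x_n),\psi)$ has full measure for every non-increasing $\psi$ with $\sum\psi(n)=\infty$.

For polynomial sequences, the answer is well understood in two situations.
\begin{itemize}
\item \emph{Degree one.} Kurzweil proved that $(n\alpha)$ is a Borel--Cantelli sequence if and only if $\alpha$ is badly approximable. For every irrational $\alpha$, Kim \cite{Ki} showed that $\liminf n\|n\alpha-x\|=0$ for almost every $x$, while Bugeaud \cite{Bu} and Schmeling and Troubetzkoy \cite{ST} obtained the dimension $1/\delta$. Fuchs and Kim \cite{FK} gave a criterion for each pair $(\alpha,\psi)$.
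\item \emph{Generic coefficients.} For $k\ge2$ and almost every $\alpha$, the sequence $(n^k\alpha)$ has Poissonian pair correlation \cite{RS}, and it follows that it is a Borel--Cantelli sequence. Other results for almost every $\alpha$ are in \cite{KP,HR}.
\end{itemize}

Our subject is the case of degree two, for a \emph{given} irrational $\alpha$. Weyl's inequality yields infinitely many solutions of $\|n^2\alpha-x\|<n^{-1/2+\ep}$ for every $x$ (see \cite{Ba}). For $x=0$, where Hardy and Littlewood \cite{HL} conjectured the exponent $1$, Zaharescu \cite{Za} reached $2/3-\ep$. We show that the exponent $1$ is attained, with a logarithm to spare, for every $\alpha$ and almost every $x$. The two theorems below are consequences of the results of Section~\ref{sec:results}.

\begin{theorem}\label{thm:intro1}
Let $P$ be a real polynomial of degree $2$ with irrational leading coefficient. Then
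\[
\liminf_{n\to\infty}\ n\log n\,\|P(n)-x\|=0\qquad\text{for almost every }x.
\]
For every $\delta\ge1$, the set of $x$ such that $\|P(n)-x\|<n^{-\delta}$ infinitely often has Hausdorff dimension $1/\delta$.

The factor $n\log n$ is optimal: if $\Phi(n)\to\infty$, there is an irrational $\alpha$ such that $\Phi(n)\,n\log n\,\|n^2\alpha-x\|\to\infty$ for almost every $x$.
\end{theorem}

Let $\mu(\alpha)$ denote the irrationality exponent of $\alpha$.

\begin{theorem}\label{thm:intro2}
If $\mu(\alpha)<3$, then $(P(n))$ is a Borel--Cantelli sequence for every quadratic polynomial $P$ with leading coefficient $\alpha$. If $\mu(\alpha)>3$, then $(n^2\alpha)$ is not a Borel--Cantelli sequence.
\end{theorem}

Theorem~\ref{thm:kurzweil} gives a necessary and sufficient condition for $(n^2\alpha)$, which also decides the case $\mu(\alpha)=3$. In contrast with Kurzweil's condition, it involves more than the size of the partial quotients.

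The closest earlier work is that of Heath-Brown \cite{HB}. Under a Diophantine condition on $\alpha$, which holds when $\mu(\alpha)=2$, he proved that the number of pairs $m<n\le N$ with $\|(n^2-m^2)\alpha\|\le X/N$ is $N(X+O_\alpha(X^{7/8}))$ for $1\le X\le\log N$. Together with a standard covering argument (Proposition~\ref{prop:cover}), this already implies that $(n^2\alpha)$ is a Borel--Cantelli sequence for those $\alpha$. It is also known that approximations of order $3$ can destroy Poissonian pair correlation \cite{RS,HB}. What is new here is the treatment of every irrational $\alpha$, the optimal rate in Theorem~\ref{thm:intro1}, and the exact characterization.

The proofs have two main ingredients. The first is a bound for the number of close pairs which is uniform in $\alpha$ and $N$: all but $O(N)$ of them come from one rational approximation $a/q$ to $\alpha$. The divisor bound would give $O(N^{1+\ep})$, but our measure statements allow no loss. The second is a selection of the indices. At the critical exponent the pairs coming from $a/q$ can be too numerous, and we keep only those $n$ for which $n^2$ has few square roots modulo $q$.

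We obtain nothing for an individual target such as $x=0$, and the method does not apply in degree $3$ or more.

Section~\ref{sec:results} contains the definitions and the full statements. Close pairs are counted in Section~\ref{sec:pairs}. The results valid for all $\alpha$ are proved in Section~\ref{sec:cover}, and the characterization in Section~\ref{sec:kurzweil}. Section~\ref{sec:examples} gives examples.

\section{Definitions and statement of results}\label{sec:results}

Lebesgue measure on $\T$ is denoted by $\lambda$, and $B(x,r)$ is the open arc of centre $x$ and radius $r$. The function $\psi$ is always positive and non-increasing. The letter $P$ stands for a real quadratic polynomial with irrational leading coefficient $\alpha$, and $W(P,\psi)=W((P(n)),\psi)$.

The convergents of $\alpha$ are $a_k/q_k$. Recall that $|q_k\alpha-a_k|<1/q_{k+1}$ and that
\[
\mu(\alpha)=1+\limsup_{k\to\infty}\frac{\log q_{k+1}}{\log q_k}.
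\]
We write $\tau(q)$ for the number of divisors of $q$, $\omega(q)$ for the number of its distinct prime factors, and $\varphi$ for Euler's function. The bounds $\tau(q)\ll_\ep q^\ep$ and $\varphi(q)\gg_\ep q^{1-\ep}$ are used freely.

\subsection{Well spread sequences}

\begin{definition}\label{def:spread}
Let $\cN$ be an infinite set of positive integers. A sequence $(x_n)$ in $\T$ is \emph{well spread along $\cN$} if there are constants $c,C>0$ and, for all large $N\in\cN$, sets of integers $A_N\subset(N/2,N]$ such that:

\smallskip
\textbf{(1)} $\#A_N\ge cN$;

\textbf{(2)} the points $x_n$, $n\in A_N$, become equidistributed in $\T$ as $N\to\infty$ in $\cN$;

\textbf{(3)} $\#\{(m,n)\in A_N^2:\ \|x_m-x_n\|\le1/N\}\le CN$.
\end{definition}

\begin{proposition}\label{prop:cover}
If $(x_n)$ is well spread along $\cN$ and $\sum_{j:\,2^j\in\cN}2^j\psi(2^j)=\infty$, then $W((x_n),\psi)$ has full measure.
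\end{proposition}

Statements of this kind are classical (see \cite{BC}). We include a proof because we need sparse sets $\cN$ and proper subsets $A_N$.

\subsection{Upper bounds for the number of close pairs}

For $\alpha\in\R$ and an integer $N\ge2$, define a norm on $\R^2$ by
\[
|(r,s)|_N=\max\big(|r|/N^2,\ N|r\alpha-s|\big).
\]
Let $(q,a)$ be a non-zero integer vector of least norm. It is primitive, and Minkowski's theorem gives $|(q,a)|_N\le N^{-1/2}$. Hence $q\ne0$, and we take $q\ge1$. We call $a/q$ the \emph{resonant fraction of $\alpha$ at scale $N$}. If there are several choices, any of them may be used.

\begin{theorem}\label{thm:pairs}
There is an absolute constant $C$ such that, for all $\alpha\in\R$ and $N\ge2$,
\[
\#\Big\{(u,v,s)\in\Z^3:\ 1\le u,v\le2N,\ \ |uv\alpha-s|\le\frac2N,\ \ \frac s{uv}\ne\frac aq\Big\}\le CN,
\]
where $a/q$ is the resonant fraction of $\alpha$ at scale $N$.
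\end{theorem}

For $0<\eta<1/2$, let
\[
\cN_\eta(\alpha)=\{N\ge2:\ N^{1+\eta}\le q_k\le N^{2-\eta}\text{ for some }k\}.
\]

\begin{corollary}\label{cor:pairs}
For $N\in\cN_\eta(\alpha)$, there are $O_\eta(N)$ pairs $m,n\le N$ with $\|P(m)-P(n)\|\le1/N$. In particular $(P(n))$ is well spread along $\cN_\eta(\alpha)$.
\end{corollary}

\subsection{Lebesgue measure of the limsup sets}

\begin{theorem}\label{thm:all}
\emph{(i)} The set $W(P,\psi)$ has full measure in each of the following cases:
\begin{itemize}
\item[(a)] $\liminf_{N\to\infty}\sum_{N<n\le N^\sigma}\psi(n)>0$ for some $\sigma\in(1,2)$;
\item[(b)] $\mu(\alpha)<3$ and $\sum\psi(n)=\infty$.
\end{itemize}

\emph{(ii)} If $\liminf_{N\to\infty}\sum_{N<n\le N^2}\psi(n)=0$, there is an irrational $\alpha$ such that $W((n^2\alpha),\psi)$ is null.
\end{theorem}

For integers $q\ge1$ and $n$, let
\[
m_q(n)=\#\{y\bmod q:\ y^2\equiv n^2\ (\mathrm{mod}\ q)\}.
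\]

\begin{definition}\label{def:adm}
An irrational number $\alpha$ is \emph{admissible} if there is $c>0$ such that, for every $q\ge1$, at least $cq$ residues $n$ modulo $q$ satisfy
\begin{equation}\label{eq:adm}
c\,m_q(n)\le\big(q^2\|q\alpha\|\big)^{1/3}.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:kurzweil}
Let $\alpha$ be irrational. Then $(n^2\alpha)$ is a Borel--Cantelli sequence if and only if $\alpha$ is admissible.
\end{theorem}

\subsection{Hausdorff measures of the limsup sets}

A \emph{gauge} is a continuous increasing function $\xi$ on $[0,\infty)$ such that $\xi(0)=0$ and $\xi(r)/r$ is monotone. The associated Hausdorff measure is $\cH^\xi$, and we write $\cH^s$ when $\xi(r)=r^s$.

We use the mass transference principle of Beresnevich and Velani \cite{BV}: if $r_n\to0$ and $\limsup_nB(x_n,\xi(r_n))$ has full Lebesgue measure, then $\cH^\xi(I\cap\limsup_nB(x_n,r_n))=\cH^\xi(I)$ for every open arc $I$.

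\begin{corollary}\label{cor:haus}
Let $I$ be a non-empty open arc.

\emph{(i)} For every $P$ and every $\delta>1$, one has $\cH^{1/\delta}(I\cap W(P,n^{-\delta}))=\infty$.

\emph{(ii)} Suppose that $\mu(\alpha)<3$, or that $P(n)=n^2\alpha$ with $\alpha$ admissible. If $\xi$ is a gauge and $\psi(n)\to0$, then
\[
\cH^\xi\big(I\cap W(P,\psi)\big)=
\begin{cases}
0&\text{if }\sum\xi(\psi(n))<\infty,\\
\cH^\xi(I)&\text{if }\sum\xi(\psi(n))=\infty.
\end{cases}
\]
\end{corollary}

\begin{remark}
\emph{1.} Part (i) of Corollary~\ref{cor:haus} follows from the mass transference principle and Theorem~\ref{thm:all}(i)(a) applied to the function $1/n$. For the divergence case of (ii), apply Theorem~\ref{thm:all}(i)(b) or Theorem~\ref{thm:kurzweil} to $\xi\circ\psi$. The convergence case holds for every sequence, by the natural covering.

\smallskip
\emph{2.} The first assertion of Theorem~\ref{thm:intro1} is Theorem~\ref{thm:all}(i)(a) for the functions $\psi(n)=1/(ln\log(n+1))$, $l=1,2,\dots$, and the dimension follows from this and Corollary~\ref{cor:haus}(i). For the last assertion we may assume that $\Phi\ge1$ is non-decreasing. We then apply Theorem~\ref{thm:all}(ii) to $\psi(n)=\Phi(n)^{-1/2}/(n\log(n+1))$.

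\smallskip
\emph{3.} Since $m_q(n)\ge1$, an admissible number satisfies
\begin{equation}\label{eq:type3}
q^2\|q\alpha\|\ge c^3\qquad(q\ge1),
\end{equation}
so that $\mu(\alpha)\le3$. Thus Theorem~\ref{thm:intro2} follows from Theorems~\ref{thm:all} and~\ref{thm:kurzweil}.
\end{remark}

\section{Upper bound for the number of close pairs: Proof of Theorem~\ref{thm:pairs}}\label{sec:pairs}

As in \cite{HB}, we fix one of the two factors and count points of a planar lattice. The argument below should be regarded as a variant of Heath-Brown's method, arranged so that no hypothesis on $\alpha$ enters.

\begin{lemma}\label{lem:lattice}
Let $\beta\in\R$ and $R,\Delta>0$. There are at most $1+4R\Delta$ pairs of coprime integers $(r,s)$ with $1\le r\le R$ and $|r\beta-s|\le\Delta$.
\end{lemma}

\begin{proof}
These points lie on distinct rays from the origin. Order them by slope. Two consecutive points form with the origin a triangle of area at least $1/2$. The triangles have disjoint interiors and lie in the parallelogram $0\le r\le R$, $|r\beta-s|\le\Delta$, whose area is $2R\Delta$.
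\end{proof}

We also need three standard estimates, valid for $x\ge z\ge y\ge2$. With $b=2^{16}$, they are
\begin{align}
\sum_{w\le x}\tau(w)^{16}&\ll x(\log x)^b,\label{eq:moment}\\
\#\{w\le x:\ w\text{ has no prime factor in }(y,z]\}&\ll x\,\frac{\log y}{\log z},\label{eq:sieve}\\
\#\{w\le x:\ w\text{ has no prime factor}>y\}&\ll x\exp\Big(-\frac{\log x}{2\log y}\Big).\label{eq:smooth}
\end{align}
The first is the usual moment bound for the divisor function. The second is Brun's upper bound sieve \cite[Theorem 2.2]{HaRi} together with Mertens' formula. The third is \cite[Theorem III.5.1]{Te}.

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
All implied constants are absolute. We may assume that $N$ is large, since the number of triples is trivially $O(N^2)$.

\medskip
\textbf{First step: reduction to primitive vectors.} For integers $1\le g,h\le2N$, put
\[
U=\frac{2N}g,\qquad V=\frac{2N}h,\qquad\Delta=\frac2{Ngh}.
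\]
Let $G(g,h)$ be the set of integer triples $(u,v,s)$ such that
\[
1\le u\le U,\quad1\le v\le V,\quad|uv\alpha-s|\le\Delta,\quad\gcd(uv,s)=1,\quad(uv,s)\ne(q,a).
\]
Let $(u,v,s)$ be a triple counted in the theorem. Since $\gcd(uv,s)$ divides $uv$, it can be written as $gh$ with $g\mid u$ and $h\mid v$. Then $(u/g,v/h,s/(gh))$ belongs to $G(g,h)$. Moreover $\#G(g,h)=\#G(h,g)$. As $\sum_{g\le h}g^{-1}h^{-4/3}$ converges, it is enough to prove that
\begin{equation}\label{eq:goal}
\#G(g,h)\ll Ng^{-1}h^{-4/3}\qquad(1\le g\le h\le2N).
\end{equation}

Lemma~\ref{lem:lattice}, applied with $\beta=v\alpha$ or $\beta=u\alpha$, and the inequalities $U\Delta\le4$ and $V\Delta\le4$ show that
\begin{equation}\label{eq:partners}
\text{each value of $u$, and each value of $v$, occurs in at most $17$ triples of $G(g,h)$.}
\end{equation}
This gives \eqref{eq:goal} when $h=1$.

\medskip
\textbf{Second step: the case $h\ge(\log N)^b$.} By \eqref{eq:moment}, the number of $w\le2N$ with $\tau(w)>h^{1/4}$ is $\ll h^{-4}N(\log N)^b\le Nh^{-3}$. By \eqref{eq:partners}, only $O(Nh^{-3})$ triples have $\max(\tau(u),\tau(v))>h^{1/4}$.

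For the other triples $\tau(uv)\le\tau(u)\tau(v)\le h^{1/2}$, so at most $h^{1/2}$ of them give the same vector $(uv,s)$. This vector is primitive, differs from $(q,a)$, and has norm at most $t=4/(gh)$. If there is any such vector, then $|(q,a)|_N\le t$ by minimality. Hence $(q,a)$ is one of the pairs counted by Lemma~\ref{lem:lattice} for the region $1\le r\le tN^2$, $|r\alpha-s|\le t/N$, and there are at most $4t^2N$ others. Therefore
\[
\#G(g,h)\ll Nh^{-3}+h^{1/2}\frac N{(gh)^2},
\]
which implies \eqref{eq:goal} because $g\le h$.

\medskip
\textbf{Third step: the case $2\le h<(\log N)^b$.} We move a prime factor from $v$ to $u$. Put
\[
D=h^3,\qquad K=gh^{1/2},\qquad Z=D^K.
\]
The interval $(D,Z]$ is covered by the intervals $(Y,2Y]$, where $Y=2^iD<Z$ and $i\ge0$. The number of these intervals is $O(K\log h)$, which is $O(h^2)$.

Call $v\le V$ \emph{exceptional} if it has no prime factor in $(D,Z]$. We claim that there are $O(V/K)$ such integers. If $Z\le V$, this is \eqref{eq:sieve}. If $Z>V$, an exceptional $v$ has no prime factor larger than $D$. Since $V\ge N^{1/2}$ and $D\le(\log N)^{3b}$, estimate \eqref{eq:smooth} bounds their number by
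\[
O\Big(V\exp\Big(-\frac{\log N}{12b\log\log N}\Big)\Big).
\]
This is $O(V/K)$, because $K\le(\log N)^{3b/2}$.

Let $\omega_Y(u)$ be the number of primes in $(Y,2Y]$ that divide $u$. Call $u\le U$ \emph{exceptional} if $\omega_Y(u)>5\log_2h$ for one of the above values of $Y$. The number $2^{\omega_Y(u)}$ counts the squarefree divisors of $u$ composed of primes in $(Y,2Y]$, so
\[
\sum_{u\le U}2^{\omega_Y(u)}\le U\prod_{Y<p\le2Y}\Big(1+\frac1p\Big)\le eU.
\]
Hence there are $O(h^2\cdot Uh^{-5})=O(Nh^{-3})$ exceptional values of $u$.

Now let $(u,v,s)\in G(g,h)$, with neither $u$ nor $v$ exceptional. Choose a prime $p\in(D,Z]$ dividing $v$, let $(Y,2Y]$ be the interval containing it, and set
\[
u'=pu,\qquad v'=v/p.
\]
Then $v'\le V/Y$, $u'\le2YU$, $\gcd(u',s)=1$ and $|u'(v'\alpha)-s|\le\Delta$. For a given $Y$, apply Lemma~\ref{lem:lattice} to each $v'$. The number of possible triples $(u',v',s)$ is at most
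\[
\frac VY\,(1+8YU\Delta)\le\frac{2N}{h^4}+\frac{64N}{(gh)^2}\ll\frac N{(gh)^2}.
\]
The original triple is determined by $(u',v',s)$ and $p$. Since $p$ is a prime factor of $u'$ in $(Y,2Y]$ and $\omega_Y(u')\le5\log_2h+1$, there are $O(\log h)$ choices for $p$.

We sum over $Y$, and use \eqref{eq:partners} for the exceptional values. This gives
\[
\#G(g,h)\ll\frac VK+\frac N{h^3}+K(\log h)^2\frac N{(gh)^2}\ll\frac{N(\log h)^2}{g\,h^{3/2}},
\]
and \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pairs}]
Let $a/q$ be the resonant fraction at scale $N$, and put $t=|(q,a)|_N$. Choose $k$ with $N^{1+\eta}\le q_k\le N^{2-\eta}$, so that $|(q_k,a_k)|_N\le N^{-\eta}$. If $(q,a)=(q_k,a_k)$, then $t\ge q_k/N^2\ge N^{\eta-1}$. Otherwise
\[
1\le|q(q_k\alpha-a_k)-q_k(q\alpha-a)|\le2tN^{1-\eta}.
\]
In both cases $1/t\le2N^{1-\eta}$.

Suppose that $1\le u,v\le2N$, $|uv\alpha-s|\le2/N$ and $s/(uv)=a/q$. Then $(uv,s)=j(q,a)$ with $1\le j\le4/t$. For each $j$ there are at most $\tau(uv)\ll_\eta N^\eta$ pairs $(u,v)$. Together with Theorem~\ref{thm:pairs}, this shows that
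\[
E:=\#\{(u,v):\ 1\le u,v\le2N,\ \|uv\alpha\|\le2/N\}\ll_\eta N.
\]

Write $P(n)=\alpha n^2+\beta n+\gamma$. For $m<n\le N$, put $u=n-m$ and $v=n+m$, so that $P(n)-P(m)=uv\alpha+u\beta$. Fix $u$. If $v_0<\dots<v_l$ are the values of $v\le2N$ with $\|uv\alpha+u\beta\|\le1/N$, then $\|u(v_i-v_0)\alpha\|\le2/N$ for $1\le i\le l$. So there are at most $N+E$ close pairs with $m<n$.

For the last assertion, let $A_N$ consist of all integers in $(N/2,N]$. Property \textbf{(2)} is then Weyl's equidistribution theorem.
\end{proof}

\section{Covering along a set of scales. Proofs of Proposition~\ref{prop:cover} and Theorem~\ref{thm:all}}\label{sec:cover}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Suppose that the conclusion fails. Then for some $n_0$ the set
\[
F=\T\setminus\bigcup_{n\ge n_0}B(x_n,\psi(n))
\]
has positive measure. The arcs $[i/N,(i+1)/N)$ will be called $N$-cells. An $N$-cell is \emph{good} if it meets $F$ and contains a point $x_n$ with $n\in A_N$.

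Let $f_N$ be the probability density which is constant on each $N$-cell $J$ and gives it the mass $\#\{n\in A_N:x_n\in J\}/\#A_N$. By \textbf{(1)} and \textbf{(3)}, $\int f_N^2\,d\lambda\le C/c^2$. By \textbf{(2)}, $\int f_N\phi\,d\lambda\to\int\phi\,d\lambda$ for every continuous $\phi$. Hence $f_N\to1$ weakly in $L^2$, and $\int_Ff_N\,d\lambda\to\lambda(F)$. For large $N\in\cN$, the Cauchy--Schwarz inequality gives
\[
\lambda(F)^2/4\le(C/c^2)\,\lambda\big(F\cap\{f_N>0\}\big).
\]
So there is $\kappa\in(0,1)$ such that at least $\kappa N$ of the $N$-cells are good, for all large $N\in\cN$.

Fix an integer $L$ with $2^L\ge8/\kappa$. By restricting $j$ to a suitable residue class modulo $L$ and dropping finitely many terms, we find $N_1<N_2<\cdots$ in $\cN$ to which the last statement applies, such that
\[
N_1\ge\max(4,2n_0),\qquad N_{i+1}\ge2^LN_i,\qquad\sum_iN_i\psi(N_i)=\infty.
\]
Put $r_i=\min(\psi(N_i),1/N_i)$. Then $\sum N_ir_i=\infty$.

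We construct pairwise disjoint arcs, all disjoint from $F$. At stage $i$ we add between $\kappa N_i/2$ and $N_i$ arcs, each of length at least $r_i$.

Suppose that the stages before $i$ are complete. Their arcs have at most $2\sum_{l<i}N_l\le2^{2-L}N_i\le\kappa N_i/2$ endpoints. Thus at least $\kappa N_i/2$ good $N_i$-cells contain none of these endpoints. Such a cell $J$ is connected and contains a point of $F$, so it is disjoint from all the earlier arcs. Choose $n\in A_{N_i}$ with $x_n\in J$, and add the arc $J\cap B(x_n,r_i)$. Its length is at least $r_i$. It is disjoint from $F$, because $n\ge n_0$ and $r_i\le\psi(n)$.

The total length of these disjoint arcs is infinite, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
(i) By Proposition~\ref{prop:cover} and Corollary~\ref{cor:pairs}, it suffices to find $\eta\in(0,1/2)$ such that
\begin{equation}\label{eq:div}
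\sum_{j:\ 2^j\in\cN_\eta(\alpha)}2^j\psi(2^j)=\infty.
\end{equation}

$\bullet$ \emph{Case (a).} Choose $\eta$ with $(2-\eta)/(1+\eta)>\sigma$, and let $M_k=\lceil2q_k^{1/(2-\eta)}\rceil$. For large $k$, every integer in $[M_k/2,M_k^\sigma]$ belongs to $\cN_\eta(\alpha)$. Since $\psi$ is non-increasing,
\[
\sum_{M_k/2\le2^j\le M_k^\sigma}2^j\psi(2^j)\ \ge\sum_{M_k<n\le M_k^\sigma}\psi(n).
\]
The right-hand side stays bounded away from $0$ as $k\to\infty$. This proves \eqref{eq:div}.

$\bullet$ \emph{Case (b).} There is $\sigma\in(1,2)$ such that $q_k\le q_{k-1}^\sigma$ for large $k$. Choose $\eta$ as above. For large $N$, the least $k$ with $q_k\ge N^{1+\eta}$ satisfies $q_k\le N^{(1+\eta)\sigma}\le N^{2-\eta}$. So $\cN_\eta(\alpha)$ contains all large integers, and \eqref{eq:div} follows by Cauchy condensation.

\smallskip
(ii) We construct the continued fraction of $\alpha$, starting from $q_0=1$. Given $q_{k-1}$, choose an integer $N_k>q_{k-1}$ such that
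\[
S_k:=\sum_{N_k<n\le N_k^2}\psi(n)\le8^{-k}.
\]
Then choose the $k$th partial quotient so that $2^kN_k^2\le q_k\le2^{k+1}N_k^2$. By monotonicity $N_k^2\psi(N_k^2)\le2S_k$, and therefore
\begin{equation}\label{eq:qpsi}
q_k\psi(q_k)\le q_k\psi(N_k^2)\le4^{1-k}.
\end{equation}
It follows that the arcs $B(n^2\alpha,\psi(n))$ with $N_k<n\le q_k$ have total length at most $2\cdot8^{-k}+2\cdot4^{1-k}$.

If $q_{k-1}<n\le N_k$, then $n^2\alpha$ lies within $N_k^2/(q_{k-1}q_k)\le2^{-k}/q_{k-1}$ of a multiple of $1/q_{k-1}$. The union of the corresponding arcs has measure at most $2^{1-k}+2q_{k-1}\psi(q_{k-1})$.

By \eqref{eq:qpsi} these bounds are summable in $k$. The Borel--Cantelli lemma shows that $W((n^2\alpha),\psi)$ is null.
\end{proof}

\section{Conditioning on the number of square roots. Proof of Theorem~\ref{thm:kurzweil}}\label{sec:kurzweil}

For $w\in\Z$, let $r_q(w)$ be the number of pairs $(u,v)$ of residues modulo $q$ such that $uv\equiv0$ and $u+v\equiv w$. The substitution $u=n-y$, $v=n+y$ shows that
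\[
m_q(n)=r_q(2n).
\]

\begin{lemma}\label{lem:arith}
Let $q\ge1$.

\emph{(i)} One has $r_q(w)=\prod_{p^e\|q}r_{p^e}(w)$, where
\[
r_{p^e}(w)=
\begin{cases}
2p^t&\text{if }p^t\|w\text{ and }2t<e,\\
p^{\lfloor e/2\rfloor}&\text{if }p^e\mid w^2.
\end{cases}
\]
In particular $r_q(w)$ depends only on $\gcd(w^2,q)$, and $m_q(n)$ only on $\gcd(n,q)$.

\emph{(ii)} If $q\mid uv$, then $r_q(u+v)$ depends only on $\gcd(u,q)$ and $\gcd(v,q)$.

\emph{(iii)} $\sum_{n\bmod q}m_q(n)\le2q\tau(q)$.

\emph{(iv)} For $c>0$, every set of at least $cq$ residues modulo $q$ contains an $n$ with $m_q(n)\gg_c2^{\omega(q)/2}$.

\emph{(v)} Let $\cA\subset\Z$ be a set defined by a condition on $\gcd(n,q)$, and let $\rho$ be its density. There are integers $c_d$ with $|c_d|\le\tau(q)$ such that
\[
\mathbf 1_{\cA}(n)=\sum_{d\mid q}c_d\,\mathbf 1_{d\mid n}.
\]
The number of elements of $\cA$ in an interval $(y,y+z]$ differs from $\rho z$ by at most $\tau(q)^2$.
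\end{lemma}

\begin{proof}
(i) The product formula is the Chinese remainder theorem. We count the $u$ modulo $p^e$ with $p^e\mid u(w-u)$. Suppose that $p^t\|w$ and $2t<e$. One of the two factors must have valuation larger than $t$, and the other then has valuation exactly $t$. So the solutions are given by $u\equiv0$ or $u\equiv w$ modulo $p^{e-t}$, and these two classes are distinct. If $p^e\mid w^2$, the solutions are the multiples of $p^{\lceil e/2\rceil}$.

(ii) It suffices to check that $\gcd((u+v)^2,q)=\gcd(u^2,v^2,q)$. Let $p^e\|q$. If $u$ and $v$ have different $p$-adic valuations, the valuation of $u+v$ is the smaller one. If they have the same valuation, it is at least $e/2$, and $p^e$ divides both sides.

(iii) The sum is at most $2\sum_{w\bmod q}r_q(w)=2\sum_{u\bmod q}\gcd(u,q)\le2q\tau(q)$.

(iv) The number of primes dividing both $n$ and $q$ has mean $S=\sum_{p\mid q}1/p$ over $n$ modulo $q$. So the given set contains an $n$ for which this number is at most $S/c$. By (i), each odd prime dividing $q$ but not $n$ contributes a factor $2$ to $m_q(n)$. Thus $m_q(n)\ge2^{\omega(q)-1-S/c}$, and $S\ll\log(2+\omega(q))$.

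(v) The expansion is M\"obius inversion on the divisors of $q$. It gives $\rho=\sum_{d\mid q}c_d/d$. The number of multiples of $d$ in $(y,y+z]$ differs from $z/d$ by at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kurzweil}: necessity]
Suppose that $\alpha$ is not admissible, and let $0<\ep<1/2$. There is $q$ such that the set
\[
\cA=\{n\in\Z:\ \ep\,m_q(n)\le(q^2\|q\alpha\|)^{1/3}\}
\]
has density less than $\ep$. Let $a$ be the integer nearest to $q\alpha$, and put $\theta=|\alpha-a/q|$ and $M=\theta^{-1/3}$. Then $(q^2\|q\alpha\|)^{1/3}=q/M$.

Every $n\notin\cA$ has $m_q(n)>q/(\ep M)$. Hence the squares of these integers occupy fewer than $\ep M$ residue classes modulo $q$. In particular $M>1/\ep$.

More than half of the residues lie outside $\cA$, so Lemma~\ref{lem:arith}(iii) gives $q/\tau(q)\le4\ep M\le2M$. Consequently
\[
\tau(q)^2\ll(q/\tau(q))^{1/2}\ll M^{1/2}<\ep^{1/2}M.
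\]
By Lemma~\ref{lem:arith}(i) and (v), $\cA$ has $O(\ep^{1/2}M)$ elements in $(0,M]$.

For $n\le M$, the point $n^2\alpha$ is within $M^2\theta=1/M$ of $an^2/q$. Treating separately $n\notin\cA$ and $n\in\cA$, we obtain
\begin{equation}\label{eq:thin}
\lambda\Big(\bigcup_{n\le M}B(n^2\alpha,1/M)\Big)\le4\ep+O(\ep^{1/2})\ll\ep^{1/2},
\end{equation}
with an absolute implied constant.

Put $M_0=0$. Choose $\ep_j\le4^{-j}$ successively, so small that the corresponding numbers $M_j$ satisfy $M_j\ge2M_{j-1}+2$. Define $\psi(n)=1/M_j$ for $M_{j-1}<n\le M_j$. This function is non-increasing, and each block contributes at least $1/2$ to $\sum\psi(n)$. By \eqref{eq:thin} and the Borel--Cantelli lemma, $W((n^2\alpha),\psi)$ is null.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kurzweil}: sufficiency]
Let $\alpha$ be admissible, with constant $c$. Implied constants may depend on $c$. We show that $(n^2\alpha)$ is well spread along the set of all positive integers. Proposition~\ref{prop:cover} and Cauchy condensation then give the result.

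\medskip
\textbf{First step: the resonant pairs.} Let $N$ be large, let $a/q$ be the resonant fraction at scale $N$, and put $\theta=|\alpha-a/q|$. Since $|q\alpha-a|\le N^{-3/2}$, we have $q\theta=\|q\alpha\|$. Define
\[
H=\min\Big(N,\frac1{N^2\theta}\Big),\qquad X=\frac qH.
\]
Then $H\le\theta^{-1/3}$, so that
\begin{equation}\label{eq:X}
X\ge(q^2\|q\alpha\|)^{1/3}.
\end{equation}

Consider integers $m<n$ in $(N/2,N]$ with $\|(n^2-m^2)\alpha\|\le1/N$. Put $u=n-m$ and $v=n+m$, and let $s$ be the integer nearest to $uv\alpha$. By Theorem~\ref{thm:pairs}, all but $O(N)$ of these pairs satisfy $s/(uv)=a/q$. We call the latter pairs \emph{resonant}. They have $uv\theta\le1/N$ and $v>N$, whence
\[
q\mid uv,\qquad1\le u\le H,\qquad1\le v\le2N.
\]
For each divisor $d$ of $q$,
\begin{equation}\label{eq:oned}
\#\{(u,v):\ 1\le u\le H,\ 1\le v\le2N,\ d\mid u,\ (q/d)\mid v\}\le\frac Hd\cdot\frac{2Nd}q=\frac{2N}X.
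\end{equation}
Every resonant pair is counted in \eqref{eq:oned} for $d=\gcd(u,q)$, and also for $d=q/\gcd(v,q)$.

If $X\ge\tau(q)$, there are therefore at most $2N$ resonant pairs. For such $N$ we let $A_N$ consist of all integers in $(N/2,N]$. Properties \textbf{(1)} and \textbf{(3)} hold, and \textbf{(2)} holds along these $N$ by Weyl's theorem.

\medskip
\textbf{Second step: the set $A_N$ when $X<\tau(q)$.} In this case $q/\tau(q)<H$. This gives $q<\tau(q)N$ and $\theta<\tau(q)/(qN^2)$. Since $\theta\ge c^3q^{-3}$ by \eqref{eq:type3}, we also get $c^3N^2<q^2\tau(q)$. Hence, as $N\to\infty$ through these values,
\begin{equation}\label{eq:sizes}
q=N^{1+o(1)},\qquad\theta\le N^{-3+o(1)},\qquad\tau(q)=N^{o(1)}.
\end{equation}
We set
\[
\cA=\{n\in\Z:\ m_q(n)\le X/c\},\qquad A_N=\cA\cap(N/2,N].
\]
By \eqref{eq:adm} and \eqref{eq:X}, the density of $\cA$ is at least $c$. Lemma~\ref{lem:arith}(i) and (v) give $\#A_N\ge cN/2-\tau(q)^2\ge cN/3$ for large $N$. This is \textbf{(1)}.

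To prove \textbf{(2)}, we use Weyl's inequality \cite[Lemma 2.4]{Va}: if $|\beta-l/r|\le r^{-2}$ with $\gcd(l,r)=1$, then
\[
\Big|\sum_{n\le y}e^{2\pi i\beta n^2}\Big|\ll_\ep y^\ep\Big(\frac{y^2}r+y+r\Big)^{1/2}.
\]
Fix an integer $k\ge1$. By Lemma~\ref{lem:arith}(v),
\[
\sum_{n\in A_N}e^{2\pi ik\alpha n^2}=\sum_{d\mid q}c_d\sum_{N/(2d)<n\le N/d}e^{2\pi ikd^2\alpha n^2}.
\]
If $d>N^{1/10}$, the inner sum has at most $N^{9/10}$ terms. If $d\le N^{1/10}$, write $kd^2a/q=l/r$ in lowest terms, so that $q/(kd^2)\le r\le q$. By \eqref{eq:sizes}, $|kd^2\alpha-l/r|=kd^2\theta\le r^{-2}$ for large $N$. Weyl's inequality with $y=N/d$ and $y=N/(2d)$ then bounds the inner sum by $N^{1/2+o(1)}$. The whole sum is at most $N^{9/10+o(1)}$ in modulus, and \textbf{(2)} follows from Weyl's criterion.

\medskip
\textbf{Third step: the resonant pairs in $A_N$.} For a resonant pair with $n\in\cA$, put
\[
f=\frac q{\gcd(u,q)},\qquad f'=\frac q{\gcd(v,q)}.
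\]
Note that $r_q(u+v)=m_q(n)\le X/c$.

\smallskip
$\bullet$ \emph{Pairs with $\min(f,f')\le X^2$.} Lemma~\ref{lem:arith}(iv), applied to $\cA$, gives $2^{\omega(q)/2}\ll X$. The number of divisors of $q$ not exceeding $X^2$ is thus at most
\[
\sum_{d\mid q}\Big(\frac{X^2}d\Big)^{1/4}\le X^{1/2}\prod_{p\mid q}\big(1-p^{-1/4}\big)^{-1}\ll X^{1/2}\,2^{\omega(q)/4}\ll X.
\]
By \eqref{eq:oned}, each value of $f$, and each value of $f'$, accounts for at most $2N/X$ resonant pairs. So there are $O(N)$ pairs of this kind.

\smallskip
$\bullet$ \emph{Pairs with $f,f'>X^2$.} Here $\tau(f)\ll\varphi(f)f^{-1/2}\le\varphi(f)/X$, and similarly for $f'$. The integer $u$ is $q/f$ times a positive integer which is coprime to $f$ and at most $f/X$. For a given $f$, the number of possible $u$ is therefore at most
\[
\frac{\varphi(f)}X+\tau(f)\ll\frac{\varphi(f)}X.
\]
In the same way, since $1/X\le N/q$, the number of possible $v$ for a given $f'$ is at most
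\[
\frac{2N\varphi(f')}q+\tau(f')\ll\frac{N\varphi(f')}q.
\]
The number of pairs of this kind is thus
\begin{equation}\label{eq:last}
\ll\frac N{qX}\sum\varphi(f)\varphi(f'),
\end{equation}
where the sum runs over the values of $(f,f')$ that occur.

Now $\varphi(f)\varphi(f')$ is the number of pairs of residues $(u,v)$ modulo $q$ with $\gcd(u,q)=q/f$ and $\gcd(v,q)=q/f'$. If $(f,f')$ occurs, all these pairs satisfy $q\mid uv$, and by Lemma~\ref{lem:arith}(ii) they all satisfy $r_q(u+v)\le X/c$. Grouping them according to $w=u+v$ gives
\[
\sum\varphi(f)\varphi(f')\le\sum_{\substack{w\bmod q\\ r_q(w)\le X/c}}r_q(w)\le\frac{qX}c.
\]
Hence \eqref{eq:last} is $O(N)$. This proves \textbf{(3)} and completes the proof.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Numbers away from the critical exponent}

\mbox{}\smallskip

$\bullet$ \emph{Algebraic irrationals and $e$.} These numbers have irrationality exponent $2$, so Corollary~\ref{cor:haus}(ii) applies to every quadratic polynomial with such a leading coefficient. The partial quotients of $e$ are unbounded. Thus $(n^2e)$ is a Borel--Cantelli sequence, whereas $(ne)$ is not.

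\smallskip
$\bullet$ \emph{Liouville numbers.} For these, $(n^2\alpha)$ is never a Borel--Cantelli sequence. Nevertheless, by Theorem~\ref{thm:intro1}, it approaches almost every point at the rate $1/(n\log n)$, and the dimension formula holds.

\subsection{Two numbers at the critical exponent}

Both numbers below satisfy $0<\liminf q^2\|q\alpha\|<\infty$. Only the first is admissible.

\smallskip
$\bullet$ \emph{The number $\alpha=\sum_{k\ge0}2^{-3^k}$.} Put $Q_k=2^{3^k}$. Then $\alpha=b_k/Q_k+\theta_k$, where $b_k$ is odd and $Q_k^{-3}\le\theta_k\le2Q_k^{-3}$. Given $q\ge1$, choose $k\ge1$ with $Q_{k-1}^2\le4q<Q_k^2$, so that $q\theta_k<1/(2Q_k)$.

If $Q_k\nmid q$, then $\|q\alpha\|\ge1/(2Q_k)\gg q^{-3/2}$, and so $q^2\|q\alpha\|\gg\tau(q)^3$. By Lemma~\ref{lem:arith}(iii), at least half of the residues satisfy $m_q(n)\le4\tau(q)$. If $q=jQ_k$, then $q^2\|q\alpha\|\ge j^3$, while Lemma~\ref{lem:arith}(i) gives $m_q(n)\le4j$ for every odd $n$. Hence $\alpha$ is admissible, and $(n^2\alpha)$ is a Borel--Cantelli sequence.

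This conclusion could not be reached by bounding the number of all close pairs. Take $N=q=Q_k$ with $k\ge1$. Every pair $m,n\le q/2$ with $m^2\equiv n^2$ modulo $q$ satisfies $\|(n^2-m^2)\alpha\|\le1/N$. There are $\frac14\sum_{n\bmod q}m_q(n)$ such pairs, and this is $\gg N\log N$ by Lemma~\ref{lem:arith}(i).

\smallskip
$\bullet$ \emph{Denominators with many prime factors.} Choose the $(k+1)$th partial quotient of $\alpha$ in $[q_k,2q_k]$ for every $k$. Then $q_k^2\le q_{k+1}\le3q_k^2$, so $\inf_qq^2\|q\alpha\|>0$ and $q_k^2\|q_k\alpha\|\le1$.

The choice can be made so that $q_{k+1}$ is divisible by any prescribed integer $R\le q_k$ coprime to $q_k$. Since $q_k$ has only $O(\log q_k)$ prime factors, we can in this way arrange that $\omega(q_k)\to\infty$. By Lemma~\ref{lem:arith}(iv), $\alpha$ is not admissible, and $(n^2\alpha)$ is not a Borel--Cantelli sequence.

\end{document}
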